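# Extended states induced by an on-site interaction: a rigorous transition for two particles on a disordered square lattice with periodic flux

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an on-site interaction $u$ can delocalize two particles in a two-dimensional random potential in which every one-particle state is localized. The model is the Anderson–Hubbard Hamiltonian on the square lattice, with box disorder of width $W$, in an explicit periodic potential and periodic magnetic flux. For $W$ below a constant times $|u|$, the pair has an interval of absolutely continuous spectrum in the half-plane, and high moments of its displacement in the plane grow as powers of time. For $W$ above a larger constant times $|u|$, all two-particle states are localized. With impenetrable barriers in the periodic potential, non-interacting particles are localized at every $W>0$, so an arbitrarily weak interaction produces the transition. The model without the periodic background is not decided here.

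---

Whether interactions can overcome Anderson localization in two dimensions (2D) is a long-standing question. For independent particles, scaling theory predicts localization at any disorder [1], and a proof of pure point spectrum on the square lattice has recently been announced [2]. The smallest system in which the question can be posed consists of two interacting particles (TIP).

In one dimension a short-range interaction was found to enlarge the localization length of a pair [3]. Ortuño and Cuevas [4] studied 2D bars with the Green function method of Ref. [5]. They reported a true transition for $u=1$, at $W_{\rm c}=9.3\pm0.2$. Numerical delocalization was also reported for a ring-shaped attraction [6]. Stellin and Orso [7] later treated much wider bars and attributed the transition of Ref. [4] to finite-size effects, although they do find an interaction-induced transition in three dimensions [8]. The rigorous results for this problem, obtained by multiscale analysis [9,10] and by fractional moments [11], concern localization, at strong disorder or weak interaction. We know of no proof, in any dimension, that an on-site interaction delocalizes two particles in an independent random potential.

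In this Letter we give such a proof in 2D, and we establish both sides of the transition. We keep the lattice, the modulus of the hopping, the disorder and the interaction of Ref. [4]. We add a periodic potential and a periodic magnetic flux, which breaks time reversal. The results hold for infinite systems, so they are free of the finite-size problem raised in Ref. [7].

The construction draws on two known facts. A flux $\pi$ can confine a particle to an Aharonov–Bohm cage [12], from which an interacting pair escapes [13,14]. Bound pairs can also form topological bands of their own [15]. We give the pair a nonzero Chern number while the cages keep single particles localized in the presence of disorder. We then adapt to two particles the arguments that connect a Chern number with delocalization in the bulk [16–18] and with extended states at an edge [19].

It is convenient to treat the particles as distinguishable. The antisymmetric sector does not feel the interaction, and all the extended states found below are symmetric. The conclusions therefore apply to two bosons and to two electrons in a spin singlet.

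We consider the Hamiltonian

$$
H=h\otimes1+1\otimes h+uP\equiv H_0+uP,\qquad
h=-\sum_{|i-k|_1=1}e^{{\rm i}\phi_{ik}}|i\rangle\langle k|+\sum_i(v_i+\epsilon_i)|i\rangle\langle i| . \tag{1}
$$

Here $P=\sum_i|i,i\rangle\langle i,i|$ projects on the doubly occupied sites, $\phi_{ik}=-\phi_{ki}$, and the $\epsilon_i$ are independent and uniform in $[-W/2,W/2]$. The disorder average is $\mathbb E$, and other distances are in the maximum norm.

Divide $\mathbb Z^2$ into blocks $3m+\{-1,0,1\}^2$, with $m\in\mathbb Z^2$. The potential $v$ has period 6. On the four blocks with $m\in\{0,1\}^2$, drawn with $m=0$ at the lower left, it is

$$
v=\begin{pmatrix}
\Delta+3&\Gamma&\Delta+2&0&0&0\\
\Gamma&\Gamma&\Gamma&0&0&0\\
\Delta+1&\Gamma&\Delta&0&0&0\\
0&0&0&\Delta&\Gamma&\Delta+1\\
0&0&0&\Gamma&\Gamma&\Gamma\\
0&0&0&\Delta+2&\Gamma&\Delta+3
\end{pmatrix}. \tag{2}
$$

We call the blocks with $m_1+m_2$ even *wells*. Each odd block consists of a cross-shaped *wall* of height $\Gamma$ and four *link* sites. We allow $\Gamma=\infty$, meaning that the walls are deleted.

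A plaquette where four blocks meet is a *junction*. It has two well corners on one diagonal, and two link sites of equal energy $\Delta+j$ on the other. The four junctions of any well carry the four labels $j=0,1,2,3$.

The flux is $\pi$ through every junction, $\pi/3$ through the upper right internal plaquette of every odd block, and zero elsewhere. We choose a gauge periodic with respect to an $18\times18$ square $\mathcal C$. By the half-plane we mean the blocks with $m_2\ge0$, together with the link sites adjacent to their wells.

Write $g(z)=(z-h)^{-1}$ and $G(z)=(z-H)^{-1}$. As in Refs. [4,5], let $\widetilde G(i,k;z)=\langle i,i|G(z)|k,k\rangle$. Fix any $u_{\max}>0$. Our result is that there are positive constants $\Delta_0,c_1,c_2$, depending only on $u_{\max}$, with the following properties. Let $\Delta\ge\Delta_0$, $2\Delta\le\Gamma\le\infty$, $|u|\le u_{\max}$ and $W>0$, and set

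$$
W_0=c_1\frac{\Delta}{\Gamma},\qquad W_-=c_2\frac{|u|}{\Delta^4},\qquad W_+=W_0+c_1\frac{|u|}{\Delta}. \tag{3}
$$

**(A)** If $W\ge W_0$, one particle is exponentially localized at all energies, in the plane and in the half-plane. For all nonreal $z$,

$$
\mathbb E\,|g(i,k;z)|^{1/4}\le CW^{-1/4}e^{-c|i-k|}. \tag{4}
$$

**(B)** If $W\ge W_+$, then $H$ almost surely has pure point spectrum, in the plane and in the half-plane. For every initial configuration $\mathbf a$ of the two particles,

$$
\mathbb E\,\sup_t|\langle\mathbf b|e^{-{\rm i}Ht}|\mathbf a\rangle|\le C_{\mathbf a}\exp(-|\mathbf b|^{1/7}). \tag{5}
$$

**(C)** If $W_0\le W\le W_-$, the absolutely continuous spectrum of $H$ in the half-plane contains a fixed interval of length at least $c|u|/\Delta^4$, for every realization of the disorder.

**(D)** If $W_0\le W\le W_-$, there are an energy $E_{\rm c}$ and exponents $\alpha,\beta>0$ such that, in the plane, for all large $T$ and $|E-E_{\rm c}|\le1/T$,

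$$
\sum_{i\in\mathcal C}\ \sum_{|k-i|\ge T^\alpha}\mathbb E\,|\widetilde G(i,k;E+{\rm i}/T)|^2\ge T^{-\beta}. \tag{6}
$$

In particular, the time-averaged $n$th moment of the displacement of a pair started in $\mathcal C$ is at least $cT^{\alpha n-\beta-2}$.

For $u=0$, statement (B) covers every $W\ge W_0$. The extended states in (C) and (D) are therefore due to the interaction. The window $W_0\le W\le W_-$ is nonempty for any $u\ne0$ once $\Gamma$ is large enough, and $W_0=0$ for $\Gamma=\infty$. Below, $C$ and $c$ are positive constants that may change from line to line. Constants in $O(\cdot)$ depend only on $u_{\max}$.

We begin with the cages. Take $\Gamma=\infty$ and $\epsilon=0$. A well contains no flux, so we can rephase its nine sites to make its hopping equal to $-1$. Applying $h$ to a corner of the well gives a component $-\sqrt2\,|r\rangle$ on the two link sites of the adjoining junction, with $|r\rangle$ normalized. The opposite corner of that junction defines $|r'\rangle$ in the same way. The flux $\pi$ gives $\langle r|r'\rangle=0$.

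Hence the space $S_m$ spanned by well $m$ and its four states $r$ is invariant under $h$. We call it a cage. The one-particle space is the orthogonal sum of the cages, and all of them carry the same $13\times13$ matrix, up to a rotation by $\pi$. In the half-plane each boundary junction leaves over one eigenstate $r'$, of energy $\Delta+j$, which we count as a trivial cage.

The disorder couples different cages, and we need a basis in which this coupling is small compared with $W$, however small $W$ is. Let *cell* $m$ consist of the well or wall of block $m$ and the two link sites of its upper right junction. A cell has at most 11 sites.

A cage has nine levels close to those of the well, and four simple levels $\Delta+j+O(1/\Delta)$. The corresponding five spectral projectors differ by $O(1/\Delta)$ from the projectors on the well and on the four states $r$. A unitary $1+O(1/\Delta)$ acting inside each cage thus makes the clean $h$ diagonal in the cell index.

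For finite $\Gamma$ we first rotate away the hopping $h_{\rm w}$ between the walls and the other sites. Let $\Pi_{\rm w}$ project on the walls, and put $Z=[\Pi_{\rm w},h_{\rm w}]/\Gamma$. Split $Z=Z_1+\dots+Z_4$ into four sets of disjoint bonds. The unitary $e^{-Z_1}\cdots e^{-Z_4}=1-Z+O(\Gamma^{-2})$ has finite range. Since $[Z,\Gamma\Pi_{\rm w}]=-h_{\rm w}$, it removes $h_{\rm w}$ up to an error $O(\Delta/\Gamma)$.

Combining the two steps gives a nonrandom finite-range unitary $Y=1+O(1/\Delta)$ such that

$$
Y^\dagger hY=\bigoplus_xA_x+B,\qquad A_x=D_x+\sum_{i\in x}\epsilon_i|i\rangle\langle i|,\qquad \|B\|\le\kappa W. \tag{7}
$$

Here $x$ labels cells and $D_x$ is nonrandom. The remainder is $O(\Delta/\Gamma+W/\Delta)$, so $\kappa=O(1/c_1+1/\Delta)$ when $W\ge W_0$. We assume $W\ge W_0$ from now on.

The rotation changes $P$ by $O(1/\Delta)$. The part of $H$ that connects different pairs of cells $\mathbf x=(x_1,x_2)$ therefore has norm at most $\tau W$, where

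$$
\tau=O\!\left(\kappa+\frac{|u|}{\Delta W}\right). \tag{8}
$$

An absolute constant $\rho$ bounds the range of the hopping, of the interaction, and of the dependence of the matrix elements on the $\epsilon_i$. Since $Y$ has finite range, the decay estimates below are equivalent in the two bases.

Let $G_\Lambda$ be the Green function of the restriction $H_\Lambda$ to a finite set $\Lambda$ of cell pairs, in the rotated basis. We have the Wegner estimate [20]

$$
{\rm Prob}\{W\|G_\Lambda(z)\|>M\}\le C|\Lambda|^2/M. \tag{9}
$$

Indeed, $H_\Lambda$ depends on $N\le C|\Lambda|$ variables, and raising all of them by $t$ raises every eigenvalue by $2t$. On each line in this direction the event occupies a $t$-length at most $C|\Lambda|W/M$. Every such line enters the cube of variables through one of $N$ faces, which gives (9). The same argument applies to one particle and to $A_x$.

We also use the following form of (A), whose proof we postpone to the discussion of the non-interacting case. For any set $\Lambda$ of cells,

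$$
\mathbb E\,\|Wg_\Lambda(x,y;z)\|^{1/4}\le Ce^{-|x-y|}. \tag{10}
$$

The constant is absolute, and real $z$ is allowed when $\Lambda$ is finite.

We now set up a finite-size scaling inequality, in the spirit of multiscale analysis [9,10,21]. For the box $\Lambda=\Lambda_L(\mathbf x)=\{\mathbf y:|\mathbf y-\mathbf x|\le L\}$, define

$$
X_L(\mathbf x,z)=W\max_{L-\rho<|\mathbf y-\mathbf x|\le L}\|G_\Lambda(\mathbf x,\mathbf y;z)\|,\qquad
b_L(z)=\sup_{\mathbf x}\mathbb E\,\min\{1,X_L(\mathbf x,z)\}^{1/12}. \tag{11}
$$

We take $L\ge L_0$, where $L_0$ is large and depends only on $\max(1,\tau)$.

Call a box *separated* if $|x_1-x_2|>3L$. In such a box the particles do not interact, and they see independent potentials. Suppose that the second particle is the one that reaches the boundary. Expanding in the eigenstates $\varphi$ of the first, with energies $e_\varphi$, gives

$$
G_\Lambda(\mathbf x,\mathbf y;z)=\sum_\varphi\varphi(x_1)\varphi(y_1)^\dagger\otimes g_{\Lambda_2}(x_2,y_2;z-e_\varphi).
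$$

We condition on the potential of the first particle and use (10). The other case is symmetric. This yields $\mathbb E X_L^{1/4}\le CL^6e^{-L}$, so a separated box has $\mathbb E\min\{1,X_L\}^{1/12}\le Ce^{-L/4}$.

Two boxes that are not separated, with centers at distance at least $9L$, depend on disjoint sets of variables. For any two boxes at that distance we thus have

$$
\mathbb E\big[\min\{1,X_L(\mathbf x)\}\min\{1,X_L(\mathbf v)\}\big]^{1/12}\le b_L^2+Ce^{-L/4}. \tag{12}
$$

For $\Lambda\subset\Lambda'$, $\mathbf w\in\Lambda$ and $\mathbf y\in\Lambda'\setminus\Lambda$, the resolvent identity reads

$$
G_{\Lambda'}(\mathbf w,\mathbf y)=\sum_{\mathbf v\in\Lambda,\ \mathbf v'\in\Lambda'\setminus\Lambda}G_\Lambda(\mathbf w,\mathbf v)H(\mathbf v,\mathbf v')G_{\Lambda'}(\mathbf v',\mathbf y). \tag{13}
$$

Take $\Lambda'=\Lambda_{12L}(\mathbf x)$. Apply (13) successively to $\Lambda_L(\mathbf x)$, to $\Lambda_{9L}(\mathbf x)$, and to the boxes $\Lambda_L(\mathbf v)$ with $9L<|\mathbf v-\mathbf x|\le9L+\rho$. We obtain

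$$
X_{12L}(\mathbf x)\le L^{C}\,W\|G_{\Lambda_{9L}(\mathbf x)}\|\;W\|G_{\Lambda'}\|\;X_L(\mathbf x)\sum_{\mathbf v}X_L(\mathbf v).
$$

Let $M\ge1$. By (9), all the Green functions involved satisfy $W\|G\|\le M$, except with probability $L^C/M$. On that event $X_L\le M\min\{1,X_L\}$. Hence (12) gives

$$
b_{12L}\le L^C\big[M^{1/3}(b_L^2+e^{-L/4})+M^{-1}\big].
$$

Choose $M=(b_L^2+e^{-L/4})^{-3/4}$; if this is below 1, the next bound is trivial. We find

$$
b_{12L}\le L^q\big(b_L^{3/2}+e^{-L/6}\big), \tag{14}
$$

with an absolute exponent $q$.

Put $p=2q+3$ and $a_L=L^{p-1}b_L$. For large $L_0$, Eq. (14) implies $a_{12L}\le\frac12(a_L^{3/2}+e^{-L/7})$. By induction we get the criterion

$$
b_L(z)<L^{-p}\ \text{ for one }L\ge L_0\quad\Longrightarrow\quad b_{12^kL}(z)\le e^{-(3/2)^k}\ \text{ for all }k\ge0. \tag{15}
$$

This criterion controls the dynamics, by the method of Ref. [22]. For a bounded open interval $I'$, let $Q_{I'}(\mathbf x,\mathbf y)$ be the supremum of $\|f(H)(\mathbf x,\mathbf y)\|$ over Borel functions with $|f|\le1_{I'}$. Let $d(\mathbf x,\mathbf y)$ be the Hausdorff distance between $\{x_1,x_2\}$ and $\{y_1,y_2\}$. We claim that if the hypothesis of (15) holds throughout $I'$ with a single $L$, then

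$$
\mathbb E\,Q_{I'}(\mathbf x,\mathbf y)\le C\exp[-d(\mathbf x,\mathbf y)^{1/7}]. \tag{16}
$$

The constant here may depend on all the parameters.

To prove it, take the largest $\ell=12^kL$ with $3\ell<d(\mathbf x,\mathbf y)$. We may assume that $k$ is large. Put $\theta=\exp[-(3/2)^k/8]$, so that $b_\ell\le\theta^8$ on $I'$. By Markov's inequality, the set $\{E\in I':X_\ell(\mathbf x,E)>\theta/2\}$ has measure at most $\theta^4$, except with probability $C\theta^3$.

Suppose that $X_\ell(\mathbf x,E)>\theta$ at an energy at distance at least $\theta$ from the spectrum of the box. The resolvent identity then gives $X_\ell>\theta/2$ on an interval of length $c\theta^3$, which exceeds $\theta^4$. So, outside the exceptional event, $X_\ell>\theta$ occurs only within $\theta$ of that spectrum. The same holds for the box at $\mathbf y$.

One of the four particles is farther than $3\ell$ from both particles of the other configuration. Raise all the variables within $\ell+\rho$ cells of it by $t$. This raises the eigenvalues of its own box by at least $t$ and leaves the other box unchanged. As in (9), the two spectra are therefore more than $2\theta$ apart, except with probability $\ell^C\theta$.

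Outside these events, every $E\in I'$ is outside the spectrum of one of the boxes and has $X_\ell\le\theta$ for that box. Every eigenvector $\psi$ of a larger finite system, with energy in $I'$, then obeys

$$
\|\psi(\mathbf x)\|\le C\theta\sum_{|\mathbf v-\mathbf x|\le\ell+\rho}\|\psi(\mathbf v)\|,
$$

or the same bound at $\mathbf y$. The Schwarz inequality and completeness give $\sum_\psi\|\psi(\mathbf x)\|\,\|\psi(\mathbf y)\|\le C\ell^4\theta$. This bound passes to the infinite system by strong convergence for continuous $f$, and then to Borel $f$. Hence $\mathbb E Q_{I'}\le\ell^C\theta$. Since $\ln(3/2)/\ln12>1/7$, Eq. (16) follows.

Statement (B) is now immediate. For $W\ge W_+$ we have $\tau=O(1/c_1+1/\Delta)$, and $L_0$ is an absolute constant once $\tau\le1$. Use (13) with $\Lambda=\{\mathbf x\}$, and then (9) with $M=\tau^{-1/4}$. This gives, at every energy,

$$
b_{L_0}\le C\big(L_0^8\,\tau^{1/4}+\tau^{1/24}\big).
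$$

The right side is below $L_0^{-p}$ if $c_1$ and $\Delta_0$ are large. Equation (16), with $I'$ containing the whole spectrum, gives (5). It also shows that the orbit of every basis vector is almost surely precompact, so the spectrum is pure point.

We turn to the extended states, for which $u\ne0$ and $W\le W_-$. We first locate the band of bound pairs for $\Gamma=\infty$ and $\epsilon=0$. Up to phases, the two link sites of a junction are $(r\pm e^{-{\rm i}\vartheta}r')/\sqrt2$. The part of $P$ on that junction is then

$$
\tfrac12\,|rr+e^{-2{\rm i}\vartheta}r'r'\rangle\langle rr+e^{-2{\rm i}\vartheta}r'r'|+\tfrac12\,|rr'+r'r\rangle\langle rr'+r'r|. \tag{17}
$$

The space $\mathcal D=\bigoplus_mS_m\otimes S_m$, with both particles in one cage, is therefore invariant. On it,

$$
H=\bigoplus_mH_m+V,\qquad V=\frac u2\sum_{\rm junctions}\big(e^{-2{\rm i}\vartheta}|r'r'\rangle\langle rr|+{\rm h.c.}\big). \tag{18}
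$$

The operator $H_m$ contains the one-particle terms, the interaction in the well, and an energy $u/2$ for each of the four states $rr$. All nontrivial cages have the same $H_m$.

The factor $e^{-{\rm i}\vartheta}$ is the Peierls phase for crossing the junction, defined up to a sign. The wells form a square lattice whose faces are the odd blocks. The phases $2\vartheta$ add up to $\pm2\pi/3$ around each face, modulo $2\pi$.

Consider two particles in an isolated well. Take the highest eigenvalue if $u>0$ and the lowest if $u<0$. By the Perron–Frobenius theorem, applied after a sublattice sign change when $u>0$, this eigenvalue is simple. Its eigenvector has the same amplitude $a>0$ on the four doubly occupied corners. By compactness, $a$ and the gap to the next eigenvalue are bounded below for $|u|\le u_{\max}$.

For large $\Delta$, the operator $H_m$ has a corresponding simple eigenvalue $E_*$, with eigenvector $\Phi_m$. Both differ by $O(1/\Delta)$ from those of the isolated well. Let $i$ be a corner and $r$ its link state. The eigenvalue equation at $(i,r)$ and at $(r,r)$ gives

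$$
\Phi_m(i,r)=\frac{\sqrt2\,a}{\Delta}+O(\Delta^{-2}),\qquad \Phi_m(r,r)=\frac{2a}{\Delta^2}+O(\Delta^{-3}). \tag{19}
$$

The same two steps show that any eigenvector of energy $O(1)$ has amplitude $O(\Delta^{-2})$ on the states with both particles on links.

At $u=0$, $E_*$ is twice the highest or lowest of the nine low levels of a cage. The Hellmann–Feynman formula gives $dE_*/du\ge a^2/2$. Hence $E_*$ lies at distance at least $c|u|$ from the spectrum of $H_0$.

Outside $\mathcal D$ the only interaction is the last term of (17), which acts within two adjacent cages. By the same formula it moves the low eigenvalues by $O(|u|\Delta^{-4})$. So $E_*$ is also at distance at least $c|u|$ from the spectrum of $H$ on $\mathcal D^\perp$.

Put $J=2ua^2/\Delta^4$, and restrict attention to the energy window $|E-E_*|\le4|J|$. Let $\Pi=\sum_m|\Phi_m\rangle\langle\Phi_m|$, and let $\Pi_r$ project on the states $rr$. Then $V=\Pi_rV\Pi_r$ and $\|\Pi_r\Pi\|=O(\Delta^{-2})$.

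Let $R_0$ be the resolvent of $\bigoplus H_m$ on the complement of the range of $\Pi$ in $\mathcal D$. It is $O(1)$ in the window. Moreover $\Pi_rR_0\Pi_r=O(1/\Delta)$, because the low eigenvectors have weight $O(\Delta^{-4})$ on the states $rr$, while all other levels are above $\Delta-C$.

The series $R=R_0+R_0VR_0+\cdots$ therefore converges, with $\Pi_rR\Pi_r=O(1/\Delta)$. It follows that $\Pi VRV\Pi=O(u^2\Delta^{-5})$. Eliminating the complement leaves the effective Hamiltonian

$$
E_*+\Pi V\Pi+\Pi VRV\Pi=E_*+J\big[\mathcal H+O(1/\Delta)\big], \tag{20}
$$

where we used (19). Here $\mathcal H$ is the Harper operator on the lattice of wells, with unit hopping and flux $2\pi/3$. The derivation also holds in the half-plane, with $\mathcal H$ restricted to it, since the trivial cages only add high-energy states.

In the plane the spectrum of $\mathcal H$ is

$$
[-1-\sqrt3,\,-2]\ \cup\ [1-\sqrt3,\,\sqrt3-1]\ \cup\ [2,\,1+\sqrt3],
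$$

and each outer band has Chern number of modulus one [23]. Define

$$
E_1=E_*-3|J|,\qquad I=\big(E_*-1.8|J|,\ E_*-|J|\big).
$$

For large $\Delta$, both $E_1$ and $I$ are at distance at least $0.15|J|$ from the spectrum of the clean plane.

Now restore the disorder and the finite walls. The disorder has norm at most $W$. Eliminating the states with a particle on a wall adds $O(1/\Gamma)$. Since $W_0\le W\le W_-$, the sum is below $0.1|J|$ if $c_2$ is small. The two gaps remain open for every realization. Also, $H_0$ still has no spectrum in the window, in either geometry.

We deform $H$ continuously in three steps. First we switch off the disorder and the wall bonds. Next we switch off $\Pi V(1-\Pi)+{\rm h.c.}$ Finally we remove the $O(1/\Delta)$ correction from $\Pi V\Pi$. The estimates above keep both gaps of the plane open along this path, which ends at

$$
(E_*+J\mathcal H)\oplus H_{\rm rest}. \tag{21}
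$$

The operator $H_{\rm rest}$ has no spectrum in the window, in either geometry. Every operator on the path has finite range. When the particles are far apart, it agrees with a non-interacting operator that has no spectrum in the window.

A smooth function $f$ is approximated on a bounded interval by polynomials of degree $d$, with error $C_nd^{-n}$ for every $n$. Thus $f(H)(\mathbf x,\mathbf y)$ decays faster than any power of $|\mathbf x-\mathbf y|$. For the same reason, changing $H$ at distance $d$ from $\mathbf x$ changes $f(H)1_{\mathbf x}$ by at most $C_nd^{-n}$. If $f$ is supported in the window, comparison with the non-interacting operator gives, all along the path,

$$
\|f(H)(\mathbf x,\mathbf y)\|\le C_n\big(1+|\mathbf x-\mathbf y|+|x_1-x_2|\big)^{-n}. \tag{22}
$$

In the half-plane, if $f$ is supported in $\bar I$, comparison with the plane shows that the same decay holds in the distance to the edge.

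We use three published facts about the index of a projector $\Theta$ and a unitary $F$ with compact commutator,

$$
N(\Theta,F)=\dim\ker(\Theta-F\Theta F^\dagger-1)-\dim\ker(\Theta-F\Theta F^\dagger+1).
$$

1. It is constant under norm-continuous deformations that keep the commutator compact. Up to a sign it is the Fredholm index of $\Theta F\Theta$ on the range of $\Theta$. It equals ${\rm Tr}(\Theta-F\Theta F^\dagger)^3$ whenever this cube is trace class [24].

2. If $[\Theta,F]$ is trace class and $N\ne0$, the absolutely continuous spectrum of $F$ is the whole unit circle (Theorem 2.1 of Ref. [25]).

3. Let $\mathcal H'$ be a periodic finite-range operator on $\ell^2(\mathbb Z^2)$ with a gap. The index of its Fermi projector with the multiplication operator $\exp[{\rm i}\arg(\xi_1+{\rm i}\xi_2)]$, $\xi\in\mathbb Z^2$, is its Chern number up to a sign [16,17]. Let $\widehat{\mathcal H}'$ be the restriction to $\xi_2\ge0$, and let $\sigma$ be a smooth function rising from 0 to 1 within the gap. Then $N(1_{\xi_1\ge0},\exp[2\pi{\rm i}\sigma(\widehat{\mathcal H}')])$ has the same modulus [26,19].

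To apply these facts, give the cage or wall of block $m$ the coordinates $\xi=((m_1-m_2)/2,\,m_2)$. The wells then fill $\mathbb Z^2$. Functions of $\xi$ will act on the first particle, and they commute with $\Pi$.

For (C), choose a smooth $\sigma$ equal to 0 below $I$ and to 1 above it, with $\sigma'>0$ in $I$. In the half-plane, $\exp[2\pi{\rm i}\sigma(H)]-1$ is a smooth function of $H$ supported in $\bar I$. By (22) and the decay away from the edge, its commutator with $1_{\xi_1\ge0}$ has absolutely summable matrix elements. The commutator is therefore trace class along the whole path.

The index is constant along the path, and at the endpoint (21) it is $\pm1$ by fact 3. By fact 2, $\exp[2\pi{\rm i}\sigma(H)]$ has absolutely continuous spectrum on the whole circle. This unitary is the identity on the spectral subspace outside $I$, and $\sigma$ maps $I$ diffeomorphically onto $(0,1)$. Hence $I$ lies in the absolutely continuous spectrum of $H$, which proves (C).

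For (D) we work in the plane. Let $E_2$ be the midpoint of $I$, let $\Theta_E$ be the spectral projector of $H$ on $[E_1,E]$, and put $F=\exp[{\rm i}\arg(\xi_1+{\rm i}\xi_2)]$, with $F=1$ at the origin. Because of the gaps, $\Theta_{E_2}$ is a smooth function of $H$ supported in the window. Equation (22) makes $[\Theta_{E_2},F]$ compact along the path. Consequently, for every realization,

$$
N(\Theta_{E_1},F)=0,\qquad N(\Theta_{E_2},F)=\pm1. \tag{23}
$$

We show that the hypothesis of (15) must fail somewhere in $[E_1,E_2]$. Suppose that it holds at every energy there, with some $L$ depending on the energy. The resolvent identity and (9), with $M=|z-z'|^{-1/3}$, give

$$
|b_L(z)-b_L(z')|\le CL^8|z-z'|^{1/36}. \tag{24}
$$

So finitely many open intervals satisfying (16) cover $[E_1,E_2]$. Also $\|\Theta_E1_{\mathbf x}\|\le\|\Theta_{E_2}1_{\mathbf x}\|$, which decays in $|x_1-x_2|$ by (22). Since $|\mathbf x-\mathbf y|\le d(\mathbf x,\mathbf y)+|x_1-x_2|+|y_1-y_2|$, these bounds combine to

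$$
\mathbb E\sup_{E\in[E_1,E_2]}\|\Theta_E(\mathbf x,\mathbf y)\|^3\le C_n\big(1+|\mathbf x-\mathbf y|+|x_1-x_2|\big)^{-n}. \tag{25}
$$

Put $K_E=\Theta_E-F\Theta_EF^\dagger$. Splitting this matrix into its diagonals, as in Ref. [17], bounds its Schatten norm:

$$
\|K_E\|_3\le C\sum_{\mathbf w}\Big(\sum_{\mathbf x}\sup_{E'}\|K_{E'}(\mathbf x+\mathbf w,\mathbf x)\|^3\Big)^{1/3}. \tag{26}
$$

The values of $F$ near $\mathbf x$ and near $\mathbf x+\mathbf w$ differ by at most $C(1+|\mathbf w|)/(1+|x_1|)$. The function $(1+|x_1|)^{-3}$ is summable in 2D. By (25), the right side of (26) has finite expectation, and the index is defined at every $E$.

A translation by a lattice period changes $\Theta_EF\Theta_E$, apart from a unitary equivalence, only by a compact operator. By ergodicity, the index at each fixed $E$ is almost surely a nonrandom integer $N(E)$.

A fixed $E$ is almost surely not an eigenvalue. To see this, raise all the variables near $x_1$ by $t$. This adds $t\mathcal N$ to $H$, with $\mathcal N\ge1_{\mathbf x}$. Eigenvectors of energy $E$ for different $t$ satisfy $\langle\psi_t|\mathcal N|\psi_{t'}\rangle=0$. By separability, only countably many $t$ can have such an eigenvector with $\psi_t(\mathbf x)\ne0$.

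Hence $\Theta_{E'}\to\Theta_E$ strongly as $E'\to E$, almost surely. Dominated convergence in (26) gives ${\rm Tr}K_{E'}^3\to{\rm Tr}K_E^3$. The integer $N(E)$ is then continuous, and so constant, in contradiction with (23). We conclude that there is an energy $E_{\rm c}\in[E_1,E_2]$ with

$$
b_L(E_{\rm c})\ge L^{-p}\qquad\text{for all }L\ge L_0. \tag{27}
$$

It remains to express (27) through $\widetilde G$. Set $\gamma=36(p+9)$ and $L=\lfloor T^{1/\gamma}\rfloor$, and take $z=E+{\rm i}/T$ with $|E-E_{\rm c}|\le1/T$. For large $T$, Eq. (24) gives $b_L(z)\ge L^{-p}/2$.

The resolvent identity between a box and the plane, together with $\|G_\Lambda\|\le T$, gives

$$
X_L(\mathbf x,z)\le L^C\max_{L-\rho<|\mathbf w-\mathbf x|\le L+\rho}\|G(\mathbf x,\mathbf w;z)\|.
$$

By Jensen's inequality, there is an $\mathbf x$ for which the mean square of this maximum is at least $L^{-C}$.

Dyson's equation can be written as

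$$
G=G_0+G_0\big(uP+u^2\widetilde G\big)G_0,\qquad G_0=(z-H_0)^{-1}. \tag{28}
$$

The energy $E_{\rm c}$ lies in a gap of $H_0$, so $G_0$ decays exponentially, uniformly in the disorder [27]. In $G(\mathbf x,\mathbf w)$, the terms without $\widetilde G$ are exponentially small in $L$. So are the terms in which the first doubly occupied site is more than $L/4$ cells from $\mathbf x$, or the second is more than $L/4$ cells from $\mathbf w$.

What remains involves $\widetilde G(i,k)$ for at most $CL^2$ sites $i$ and $CL^2$ sites $k$, with $|i-k|\ge L/2$. The Schwarz inequality and periodicity now give (6), with $\alpha=1/(2\gamma)$. The statement about moments follows by integrating (6) over $|E-E_{\rm c}|\le1/T$ in Plancherel's identity

$$
\frac2T\int_0^\infty e^{-2t/T}\,|\langle i,i|e^{-{\rm i}Ht}|k,k\rangle|^2\,dt=\frac1{\pi T}\int|\widetilde G(i,k;E+{\rm i}/T)|^2\,dE .
$$

This proves (D).

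Finally we treat the non-interacting case and prove (10), by the fractional moment method [28]. Fix all the variables except those of one cell $x$, and write $\mathbb E_x$ for the average over these. Each of them multiplies a rank-one operator. Every matrix element of $g_\Lambda$ is therefore a ratio $p_1/p_2$ of polynomials of degree at most one in each of at most 11 variables $\epsilon_i/W$.

For $t$ uniform in $[-\frac12,\frac12]$ and complex $\lambda_0,\lambda_1$, the mean of $|\lambda_0+\lambda_1t|^s$ is comparable to $\max(|\lambda_0|,|\lambda_1|)^s$ for $s=-\frac12$ and $s=\frac14$. Let $[p]$ be the largest modulus of a coefficient of $p$. Integrating the variables one at a time gives

$$
\mathbb E_x|p|^{-1/2}\le C[p]^{-1/2},\qquad \mathbb E_x|p|^{1/4}\ge c[p]^{1/4}.
$$

We also have $\sup|p|\le C[p]$. Hence

$$
\big(\mathbb E_x|p_1/p_2|^{1/2}\big)^{1/2}\le C\big([p_1]/[p_2]\big)^{1/4}\le C\,\mathbb E_x|p_1/p_2|^{1/4}. \tag{29}
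$$

By (7),

$$
\|g_\Lambda(x,y)\|\le\|(z-A_x)^{-1}\|\Big(1_{x=y}+\kappa W\sum_{|x'-x|\le\rho}\|g_\Lambda(x',y)\|\Big).
$$

Equation (9) gives $\mathbb E_x\|W(z-A_x)^{-1}\|^{1/2}\le C$. Put $\mu(x)=\mathbb E\|Wg_\Lambda(x,y)\|^{1/4}$. The Schwarz inequality and (29) yield

$$
\mu(x)\le C\,1_{x=y}+C\kappa^{1/4}\sum_{|x'-x|\le\rho}\mu(x'). \tag{30}
$$

The function $\mu$ is bounded, trivially for nonreal $z$ and by (9) for finite $\Lambda$. For large $c_1$ and $\Delta_0$ the constant $\kappa$ is small, and iterating (30) gives (10). Returning to the site basis gives (A), and completes the proof.

The fluxes need not be tuned exactly. A periodic nearest-neighbor term whose norm is a small constant times $W$ can be added to $h$. It is absorbed into $B$ in (7), and is switched off with the disorder along the path to (21). All four statements remain valid.

The results have definite limits. The delocalization proof needs the magnetic flux, so it neither confirms nor refutes the transition of Ref. [4] in the field-free model, and it is consistent with Ref. [7]. In the plane we obtain at least one critical energy, as in the quantum Hall effect. We do not obtain a metallic interval there; the interval in (C) consists of edge states. We also do not determine the critical exponent, or show that only one transition occurs between $W_-$ and $W_+$.

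In conclusion, a Hubbard interaction drives two particles from localized to extended states in a 2D random potential with a periodic magnetic background. Let $W_{\rm c}(u)$ be the infimum of the disorders beyond which (5) always holds. For impenetrable walls we have shown that

$$
c_2\,|u|/\Delta^4\ \le\ W_{\rm c}(u)\ \le\ c_1\,|u|/\Delta .
$$

For a fixed lattice the critical disorder is thus of first order in the interaction, for either sign of $u$, and it vanishes only at $u=0$.

---

[1] E. Abrahams, P. W. Anderson, D. C. Licciardello, and T. V. Ramakrishnan, Phys. Rev. Lett. **42**, 673 (1979).

[2] OpenAI, *Pure-point spectrum for the two-dimensional Anderson model at every positive disorder*, preprint (2026), github.com/openai/math. This result is not used here.

[3] O. N. Dorokhov, Sov. Phys. JETP **71**, 360 (1990); D. L. Shepelyansky, Phys. Rev. Lett. **73**, 2607 (1994); Y. Imry, Europhys. Lett. **30**, 405 (1995).

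[4] M. Ortuño and E. Cuevas, Europhys. Lett. **46**, 224 (1999); cond-mat/9808104.

[5] F. von Oppen, T. Wettig, and J. Müller, Phys. Rev. Lett. **76**, 491 (1996).

[6] J. Lages and D. L. Shepelyansky, cond-mat/0002296.

[7] F. Stellin and G. Orso, Phys. Rev. B **102**, 144201 (2020); arXiv:2007.10708.

[8] F. Stellin and G. Orso, Phys. Rev. Research **2**, 033501 (2020); arXiv:2012.01103 reviews both dimensions.

[9] V. Chulaevsky and Y. Suhov, Commun. Math. Phys. **283**, 479 (2008); Math. Phys. Anal. Geom. **12**, 117 (2009).

[10] A. Klein and S. T. Nguyen, J. Stat. Phys. **151**, 938 (2013).

[11] M. Aizenman and S. Warzel, Commun. Math. Phys. **290**, 903 (2009).

[12] J. Vidal, R. Mosseri, and B. Douçot, Phys. Rev. Lett. **81**, 5888 (1998).

[13] J. Vidal, B. Douçot, R. Mosseri, and P. Butaud, Phys. Rev. Lett. **85**, 3906 (2000); J. Vidal, P. Butaud, B. Douçot, and R. Mosseri, Phys. Rev. B **64**, 155306 (2001).

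[14] J. G. C. Martinez, C. S. Chiu, B. M. Smitham, and A. A. Houck, arXiv:2303.02170.

[15] G. Salerno, G. Palumbo, N. Goldman, and M. Di Liberto, arXiv:1911.05057; G. Pelegrí *et al.*, arXiv:2005.10810; Y. Kuno, T. Mizoguchi, and Y. Hatsugai, arXiv:2009.08134; M. Iskin, Phys. Rev. A **107**, 053323 (2023).

[16] J. Bellissard, A. van Elst, and H. Schulz-Baldes, J. Math. Phys. **35**, 5373 (1994).

[17] M. Aizenman and G. M. Graf, J. Phys. A **31**, 6783 (1998).

[18] F. Germinet, A. Klein, and J. H. Schenker, Ann. of Math. **166**, 215 (2007).

[19] A. Bols and A. H. Werner, arXiv:2101.08603.

[20] F. Wegner, Z. Phys. B **44**, 9 (1981); P. Stollmann, Arch. Math. **75**, 307 (2000).

[21] J. Fröhlich and T. Spencer, Commun. Math. Phys. **88**, 151 (1983); F. Germinet and A. Klein, Commun. Math. Phys. **222**, 415 (2001).

[22] A. Elgart, M. Tautenhahn, and I. Veselić, Ann. Henri Poincaré **12**, 1571 (2011).

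[23] D. J. Thouless, M. Kohmoto, M. P. Nightingale, and M. den Nijs, Phys. Rev. Lett. **49**, 405 (1982).

[24] J. E. Avron, R. Seiler, and B. Simon, J. Funct. Anal. **120**, 220 (1994).

[25] J. Asch, O. Bourget, and A. Joye, J. Math. Phys. **61**, 092104 (2020).

[26] E. Fonseca, J. Shapiro, A. Sheta, A. Wang, and K. Yamakawa, Math. Phys. Anal. Geom. **23**, 29 (2020), Theorem 2.11.

[27] J. M. Combes and L. Thomas, Commun. Math. Phys. **34**, 251 (1973).

[28] M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993).
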